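\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\pt}{\mathsf{p}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

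\begin{document}

\title{Bilinear equations for stable pairs on rational $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the descendent invariants of stable pairs on a rational
$3$-fold with a ruling satisfy bilinear equations of Hirota type.
Unlike the Virasoro constraints, the equations relate different curve classes.
They hold equivariantly and for all descendents.
For $\PP^1\times\PP^1\times\PP^1$, we show that they determine the full
equivariant theory from the curve classes of degree $0$ over one factor.
The $3$-leg descendent vertex, and hence the stable pairs theory of every
toric $3$-fold, is therefore obtained from the $2$-leg vertex by a
quadratic recursion.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Stable pairs}
Throughout the paper, $X$ is a nonsingular projective rational $3$-fold over
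$\CC$ with an action of a torus $\TT$, which may be trivial. We write
$P_n(X,\beta)$ for the moduli space of stable pairs $\OO_X\to F$ with
$\chi(F)=n$ and support class $\beta$, see \cite{PT}. It is projective,
is empty for $n\ll 0$, and has a virtual class of dimension
$$d_\beta=\int_\beta c_1(X)\,.$$
For $\beta=0$, the space is a point if $n=0$ and is empty otherwise.
The universal pair, placed in degrees $0$ and $1$, is a complex $\bI$ on
$X\times P_n(X,\beta)$ of rank $1$ and trivial determinant.

By a {\em descendent} we mean a supercommutative polynomial $D$ in symbols
$\ch_k(\gamma)$, where $k\geq0$ and $\gamma\in H^*_\TT(X,\QQ)$.
A descendent can be evaluated on any $K$-theory class $\bE$ on a product
$X\times M$ by the rule\footnote{Here $\pi$ is the projection to $M$.
On $\bI$, our $\ch_k(\gamma)$ is the negative of the class with the same name
in \cite{MOOP}.}
$$\ch_k(\gamma)(\bE)=\pi_*\big(\mathrm{ch}_k(\bE)\cdot\gamma\big)\in H^*_\TT(M)\,.$$
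We write $\bE e^z$ for the twist of $\bE$ by a line bundle on $M$ with first
Chern class $z$. The invariants which concern us are
$$\langle D\rangle_{n,\beta}=\int_{[P_n(X,\beta)]^{vir}}D(\bI)\,.$$

\subsection{Linear and bilinear constraints}
Two systems of equations govern the descendent integrals over the moduli
spaces of curves \cite{Kon,Wit}. The Virasoro constraints are linear in the
partition function. The KdV equations, in Hirota's form, are bilinear.

For stable pairs, a system of the first kind was conjectured in \cite{OOP}.
It was proven for stationary descendents on toric $3$-folds by Moreira,
Oblomkov, Okounkov, and Pandharipande \cite{MOOP}. See \cite{BLM} for other
moduli spaces of sheaves and \cite{Vir} for Gromov-Witten theory.
Each Virasoro constraint for stable pairs concerns a single moduli space.
The constraints remain true if every virtual class is multiplied by a
constant of its own, so they cannot relate one curve class to another.
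Our goal is a system of the second kind.

\subsection{The bilinear equations}\label{sec:equations}
A {\em ruling} of $X$ is a surjective morphism to a projective surface with
general fiber $\PP^1$. Let $f_1$ be the fiber class of a ruling. Fix a Chern
character of rank $2$,
$$v=2+c+v_2+v_3\in H^{2*}(X,\QQ)\,,\qquad c\in\Pic(X)\,,\qquad
\Delta=c^2-4v_2\,,$$
for which $c\cdot f_1$ is odd. Let $f_2$ be a second curve class of one of the
following two types:
\begin{enumerate}
\item[(a)] $f_2\neq f_1$ is the fiber class of another ruling, and $c\cdot f_2$ is odd,
\item[(b)] $f_2=H^2$ for an ample class $H$ with $K_X\cdot H^2\leq0$ and
$\Delta\cdot H<0$.
\end{enumerate}
Type (a) occurs for $(\PP^1)^3$, for the variety of flags in $\CC^3$, and for the
blow-up of $\PP^3$ in two points. It also occurs for a suitable blow-up of every
rational $3$-fold, since some blow-up maps birationally onto $(\PP^1)^3$.

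A {\em wall} for $v$ is a collection
$$\alpha=(L',n',\beta';L'',n'',\beta'')$$
of line bundles, integers, and effective (possibly zero) curve classes which
satisfies
\begin{equation}\label{wall}
\mathrm{ch}(I'\otimes L')+\mathrm{ch}(I''\otimes L'')=v\,,\qquad
\xi\cdot f_1>0>\xi\cdot f_2\,.
\end{equation}
Here $\xi=c_1(L')-c_1(L'')$, and $\mathrm{ch}(I')$ and $\mathrm{ch}(I'')$ are
the Chern characters of stable pairs of types $(n',\beta')$ and $(n'',\beta'')$.
Let
$$P_\alpha=P_{n'}(X,\beta')\times P_{n''}(X,\beta'')\,,\qquad
\bA=\bI'\otimes L'\,,\qquad \bB=\bI''\otimes L''\,.$$
All line bundles on $X$ are linearized to have weight $0$ at a chosen
$\TT$-fixed point $o\in X$. The two factors of $P_\alpha$ are coupled by
$$\Theta=R\HH om_\pi(\bA,\bB)+R\HH om_\pi(\bB,\bA)^\vee$$
through the kernel
\begin{equation}\label{kernel}
\KK_\alpha(z)=(-1)^{\chi(A,B)}\sum_{i\geq0}(-1)^i\,c_i(\Theta)\,(2z)^{\rk\Theta-i}\,,
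\end{equation}
where $\chi(A,B)$ is the rank of $R\HH om_\pi(\bA,\bB)$.
We write $\Res_z$ for the coefficient of $z^{-1}$.

\begin{theorem}\label{thm:bilinear}
Only finitely many walls for $v$ have $P_\alpha\neq\emptyset$.
For every descendent $D$,
\begin{equation}\label{bilinear}
\sum_\alpha\Res_z\int_{[P_\alpha]^{vir}}
D\big(\bA e^z+\bB e^{-z}\big)\cdot\KK_\alpha(z)=0\,.
\end{equation}
\end{theorem}

Grothendieck-Riemann-Roch and the K\"unneth decomposition of the diagonal express
the integrand in terms of the descendents of $\bI'$ and $\bI''$.
Equation \eqref{bilinear} is therefore a relation of the form
$$\sum\ \langle D'\rangle_{n',\beta'}\,\langle D''\rangle_{n'',\beta''}=0$$
with explicit classical coefficients. No other invariants appear.
The total curve class varies from wall to wall, since \eqref{wall} gives
\begin{equation}\label{degree}
4(\beta'+\beta'')=\Delta+\xi^2\,.
\end{equation}

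\subsection{Reconstruction}\label{sec:recintro}
To measure the strength of the equations, we consider
$$Y=\PP^1\times\PP^1\times\PP^1\,.$$
Let $H_i$ be the pull-back of the point class of the $i^{th}$ factor, and let
$f_i$ be the dual basis of curve classes. We write $(d_1,d_2,d_3)$ for
$\sum d_if_i$, and we call a class {\em vertical} if $d_3=0$.
The torus $\TT$ may be any subtorus of $(\CC^*)^3$.

Let $R=H^*_\TT(\bullet)$. Let $\DD_{\mathrm{PT}}$ be the polynomial ring over $R$ on
the symbols $\ch_k(\gamma)$ of positive degree $k+\deg\gamma-3$, where $k\geq2$ and
$\gamma$ is a square-free monomial in the $H_i$. On $\bI$, the remaining symbols
are constants determined by $n$ and $\beta$.

\begin{definition}\label{def:system}
A {\em descendent system} on $Y$ is a collection of $R$-linear maps
$$\langle\,\cdot\,\rangle_{n,\beta}:\DD_{\mathrm{PT}}\to R$$
of degree $-d_\beta$, indexed by integers $n$ and effective classes $\beta$,
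which for each $\beta$ vanish when $n\ll0$.
\end{definition}

The equations \eqref{bilinear} of type (a) attached to $f_1$ and $f_2$ make sense
for any descendent system. The sums are finite by
Proposition \ref{prop:finite} below.

\begin{theorem}\label{thm:rec}
The stable pairs theory of $Y$ is the only descendent system which satisfies
the equations \eqref{bilinear} and has the geometric values in the vertical classes.
\end{theorem}

The proof is an induction on the curve class in which each step is a linear
problem. Descendents of $1$ require no special treatment.

The building block of the toric theory is the equivariant descendent vertex
of \cite{PTv}. With at most two legs, the vertex is a sum over isolated fixed points.
With three legs, the fixed loci can have positive dimension.
The vertical classes of $Y$ involve only vertices of the first sort.

\begin{theorem}\label{thm:vertex}
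The bilinear equations for $Y$ determine the $3$-leg equivariant descendent
vertex from the $2$-leg vertex. Together with the $2$-leg vertex, they therefore
determine all descendent invariants of stable pairs on all nonsingular toric $3$-folds.
\end{theorem}

\subsection{Path of the proof}
A rank $2$ sheaf of class $v$ is unstable along $f_1$, and also along $f_2$.
It therefore carries two canonical rank $1$ subsheaves. We study the stack $\UU$ of
rank $2$ complexes for which the two are different. A torus bundle over $\UU$
turns out to be a proper Deligne-Mumford stack with a virtual class and a
$\CC^*$-action. The fixed loci are gerbes over the spaces $P_\alpha$, and there
are no others. Theorem \ref{thm:bilinear} then follows by localization.

For Theorem \ref{thm:rec}, we vary $v$ in a family $v_s$ along which the
unknown invariants do not change. The dependence on $s$ converts the
vanishing of a residue into the vanishing of an entire polar part.

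\subsection{Earlier work}
Wall-crossing between chambers in which the moduli of sheaves on a rational
surface are empty is a basic tool of G\"ottsche \cite{Got} and
G\"ottsche-Zagier \cite{GZ}. Bilinear equations of the shape \eqref{bilinear},
with a sum over a lattice, are familiar from the blow-up equations of
Nakajima-Yoshioka \cite{NY}. The use of a master space goes back to
Thaddeus \cite{Tha} and, for virtual classes, to Mochizuki \cite{Moc} and
Kiem-Li \cite{KL}. Each summand of \eqref{bilinear} is an instance of Joyce's
Lie bracket, and Joyce's theory \cite{Joy} treats wall-crossing for sheaves on
Fano $3$-folds, see also \cite{KM}. We work with complexes and do not assume that
$X$ is Fano, so we construct the master space directly. The complexes are of the
kind studied by Lo \cite{Lo}, and properness is proven with Langton's
modifications \cite{Lan}.

A different reduction from three legs to two, via relative geometries, is given
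in \cite{MOOP2,PP}. For the Calabi-Yau vertex without descendents, a bilinear
recurrence was found by Jenne, Webb, and Young \cite{JWY}.

\subsection{What is not proven}
Our equations require a ruling. They apply to blow-ups of $\PP^3$, but $\PP^3$
itself is reached only through Theorem \ref{thm:vertex}. We do not know whether
the initial data of Theorem \ref{thm:rec} can be removed by using all three
rulings of $Y$. We also do not identify a hierarchy of commuting flows behind
\eqref{bilinear}, and we make no claim about the Virasoro conjecture of \cite{OOP}.

\subsection{Plan of the paper}
The stack $\UU$ is studied in Section \ref{sec:complexes}.
Theorem \ref{thm:bilinear} is proven in Section \ref{sec:master},
Theorem \ref{thm:rec} in Section \ref{sec:rec}, and Theorem \ref{thm:vertex} in
Section \ref{sec:vertex}. Examples are computed in Section \ref{sec:examples}.

\section{Complexes of rank $2$}\label{sec:complexes}

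\subsection{Overview}
We fix $v$, $f_1$, and $f_2$ as in Section \ref{sec:equations}.
Effective divisors have nonnegative degree on $f_1$ and $f_2$, and
$$K_X\cdot f_1=-2\,,\qquad K_X\cdot f_2\leq0\,.$$
The results of Sections \ref{sec:PT} and \ref{sec:lines} hold over any
extension field of $\CC$. The generic point of $X$ is denoted by $\eta$.

\subsection{PT complexes}\label{sec:PT}
A {\em PT complex} is a perfect complex $E$ on $X$ with cohomology in degrees
$0$ and $1$ for which
\begin{itemize}
\item $\HH^0(E)$ is torsion free and $\HH^1(E)$ has finite length,
\item the local cohomology $H^1_x(E)$ vanishes at every closed point $x$.
\end{itemize}
The first condition implies $H^i_x(E)=0$ for $i\leq 0$.
An extension of PT complexes is a PT complex.

The vanishing of $H_x^{\leq1}(E)$ for all $x$ says that $E$ has Tor-amplitude in
degrees $\geq-1$. A map of vector bundles is injective with torsion free cokernel
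exactly when it degenerates in codimension at least $2$. Hence $E$ is a PT complex
if and only if it has Tor-amplitude in $[-1,1]$ and
$$\dim\HH^1(E)\leq0\,,\qquad\dim\HH^1(E^\vee)\leq1\,.$$
In particular, the PT condition is open in families.

\begin{lemma}\label{lem:PT}
Let $E$ and $E'$ be PT complexes.
\begin{enumerate}
\item[(i)] $\Ext^{<0}(E,E')=0$, and a morphism $E\to E'$ which vanishes at $\eta$ is zero.
\item[(ii)] If $\mathrm{ch}(E)=\mathrm{ch}(E')$, a morphism $E\to E'$ which is
invertible at $\eta$ is invertible.
\item[(iii)] The PT complexes of rank $1$ are the stable pairs twisted by line bundles.
\item[(iv)] If $E$ has rank $2$ and $\ell\subset E_\eta$ is a line, there is an exact triangle
\begin{equation}\label{triangle}
A\to E\to B
\end{equation}
with $A$ and $B$ PT complexes of rank $1$ and $A_\eta=\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The only possible negative group is $\Hom(\HH^1(E),\HH^0(E'))$, which vanishes.
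A morphism which vanishes at $\eta$ vanishes on $\HH^0(E)$, so it factors through
$\HH^1(E)[-1]$. It is then zero because $H_x^{\leq1}(E')=0$.

(ii) The cone $C$ has cohomology in degrees $0$ and $1$, and $\HH^1(C)$ has finite
length. Since $\mathrm{ch}(C)=0$, the sheaf $\HH^0(C)$ has the same finite length.
The group $H^0_x(C)$ lies between $H^0_x(E')=0$ and $H^1_x(E)=0$. So $C=0$.

(iii) After a twist, $\HH^0(E)$ is the ideal of a subscheme of dimension at most $1$.
Its inclusion in $\OO_X$ extends to $E$, since $\Ext^2(\HH^1(E),\OO_X)=0$.
The cone of $E\to\OO_X$ is a sheaf $F$ with $H^0_x(F)=H^1_x(E)=0$, and $\OO_X\to F$ has
cokernel $\HH^1(E)$. So $E$ is a stable pair. The converse follows from the same
equality of local cohomology groups.

(iv) Let $A_0\subset\HH^0(E)$ be the saturated subsheaf defined by $\ell$, and let
$B_0$ be the cone of $A_0\to E$. Then $\HH^0(B_0)$ is torsion free and $\HH^1(B_0)$ has
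finite length, so $T=\bigoplus_xH^1_x(B_0)$ has finite length. Let $B$ be the cone
of the natural map $T[-1]\to B_0$. We have $H_x^{\leq1}(B)=0$, and $B$ agrees with $B_0$
away from finitely many points. So $B$ is a PT complex. The fiber $A$ of $E\to B$ has
cohomology sheaves $A_0$ and $T$, and $H^1_x(A)=0$ by the long exact sequence.
\end{proof}

\subsection{The two destabilizing lines}\label{sec:lines}
Let $E$ be a PT complex of class $v$. For a line $\ell\subset E_\eta$, define
$$\xi(\ell)=c_1(A)-c_1(B)$$
using \eqref{triangle}. Any triangle of PT complexes with $A_\eta=\ell$ gives the same
class. If $\ell'\neq\ell$, the composition $A'\to E\to B$ is nonzero at $\eta$. Hence
\begin{equation}\label{antieff}
-\xi(\ell)-\xi(\ell')\ \ \text{is effective or zero whenever}\ \ \ell\neq\ell'\,.
\end{equation}

\begin{lemma}\label{lem:lines}
For $i=1,2$, there is exactly one line $\ell_i=\ell_i(E)$ with $\xi(\ell_i)\cdot f_i>0$.
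If $\ell_1\neq\ell_2$, then $\xi(\ell_1)\cdot f_2<0$ and $\xi(\ell_2)\cdot f_1<0$.
\end{lemma}

\begin{proof}
Uniqueness and the last claim follow from \eqref{antieff}.
On the generic fiber of a ruling with $c\cdot f_i$ odd, $E$ is a rank $2$ bundle of odd
degree. It is unstable by Grothendieck's theorem, and its Harder-Narasimhan subbundle
gives $\ell_i$. In type (b), the sheaf $\HH^0(E)$ violates Bogomolov's inequality for
$H$, and its destabilizing subsheaf gives $\ell_2$.
\end{proof}

\subsection{Finiteness of the walls}

\begin{proposition}\label{prop:finite}
Only finitely many collections $(L',\beta',L'',\beta'')$ occur in the walls for $v$.
Each of them determines $n'+n''$.
\end{proposition}

\begin{proof}
By \eqref{wall} and \eqref{degree}, it is enough to bound $\xi$. For each nef
divisor $N$, equation \eqref{degree} bounds $\xi^2N$ from below. Let $N_1$ be the
pull-back of a very ample divisor under the first ruling. In type (a), define $N_2$ in
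the same way from the second ruling. In type (b), let $N_2=H$. Then $N_i^2$ is a positive
multiple of $f_i$, and
$$p=N_1^2N_2>0\,,\qquad q=N_1N_2^2>0\,.$$
Consider the integers
$$a=\xi N_1^2>0\,,\qquad b=-\xi N_2^2>0\,,\qquad m=\xi N_1N_2\,.$$

On a general surface $\Sigma\in|N_1|$, the classes $N_1$ and $N_2$ span a hyperbolic plane.
The projection of $\xi$ to this plane has square $(2pam-qa^2)/p^2$. By the Hodge index
theorem, this number is at least $\xi^2N_1$. So there is a constant $C$ with
$$2pm\geq qa-C\,.$$
In type (a), the same argument for $N_2$ gives $-2qm\geq pb-C$. In type (b), we have
$\xi^2H>0$ by \eqref{degree} and $\xi H^2<0$, so the Hodge index theorem gives $m<0$.
In both cases $m$ is bounded from above, and therefore $a$ and $m$ are bounded.

As $\xi^2N_1$ is bounded from below, $\xi|_\Sigma$ lies in finitely many numerical classes.
Hence $\xi N_1H'$ is bounded for any fixed ample class $H'$. The quadratic form $\xi^2H'$
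on $\Pic(X)$ is negative definite on the orthogonal complement of $N_1$, since
$N_1^2H'>0$. The lower bound on $\xi^2H'$ now leaves finitely many $\xi$.
\end{proof}

\subsection{The stack $\UU$}
By Lemma \ref{lem:PT}(i) and \cite{Lie}, the PT complexes of class $v$ form an algebraic
stack, locally of finite type. It has a derived enhancement with tangent complex
$R\Hom(E,E)[1]$, see \cite{TV}. Let $\UU$ be the locus where $\ell_1(E)\neq\ell_2(E)$.
By Lemmas \ref{lem:PT} and \ref{lem:lines}, $E$ lies in $\UU$ exactly when there is a
triangle \eqref{triangle} in which $(A,B)$ is a point of $P_\alpha$ for some wall $\alpha$.

\begin{proposition}\label{prop:U}
The locus $\UU$ is an open substack of finite type. For $E\in\UU(\CC)$, we have
$\Ext^{\geq3}(E,E)=0$. Either $E$ is simple, or $E=A\oplus B$ with $(A,B)\in P_\alpha$
and $\mathrm{Aut}(E)=\CC^*\times\CC^*$.
\end{proposition}

\begin{proof}
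In a family over an integral base, the triangle attached to $\ell_1$ at the generic
point spreads out over a dense open set. So $\xi(\ell_1)$ is a constructible function,
and $\UU$ is constructible.

Next, $E\notin\UU$ if and only if $\Hom(E,L)\neq0$ for a line bundle $L$ such that
$c-2c_1(L)$ is positive on both $f_1$ and $f_2$. In one direction, take $L=\det B$ for
the triangle of $\ell_1=\ell_2$. In the other, the generic kernel $\ell$ of $E\to L$ has
$\xi(\ell)-c+2c_1(L)$ effective or zero, so $\ell=\ell_1=\ell_2$. By semicontinuity, the
complement of $\UU$ is stable under specialization. Hence $\UU$ is open.
It is of finite type by Proposition \ref{prop:finite}, because extensions of bounded
families are bounded.

Let $A\to E\to B$ be the triangle of $\ell_1$. Each of the classes
$$K_X\,,\qquad K_X-\xi\,,\qquad K_X+\xi$$
is negative on $f_1$ or on $f_2$. By Lemma \ref{lem:PT}(i), there are no nonzero maps
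from $A$ or $B$ to $A\otimes K_X$ or $B\otimes K_X$. Thus $\Ext^{\leq0}(E,E\otimes K_X)=0$,
and Serre duality gives the vanishing of $\Ext^{\geq3}(E,E)$.

Automorphisms of $E$ preserve $\ell_1$ and $\ell_2$, and their eigenvalues are constants.
They span $\Hom(E,E)$, which is therefore a subalgebra of $\CC\times\CC$.
If it is all of $\CC\times\CC$, the idempotents split $E$.
\end{proof}

\section{Theorem \ref{thm:bilinear}: the master space}\label{sec:master}

\subsection{Construction}
Let $C\subset X$ be a $\TT$-invariant flat limit of general fibers of the first ruling.
The stack $\UU$ carries the line bundles
$$\lambda_0(E)=\det R\Gamma(E\otimes\OO_o)\,,\qquad
\lambda_1(E)=\det R\Gamma(E\otimes\OO_C)\,,$$
where the tensor products are derived. The scalar automorphisms of $E$ act on them
with weights $2$ and
$$r=c\cdot f_1+2\,.$$
Let $\bM$ be the stack of triples $(E,\sigma_0,\sigma_1)$, where $E\in\UU$ and $\sigma_i$ is a
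trivialization of $\lambda_i(E)$.

Since $r$ is odd, a triple with $E$ simple has no automorphisms. If $E=A\oplus B$, the
automorphism group of the triple is cyclic of order $\xi\cdot f_1$.
By Proposition \ref{prop:U}, $\bM$ is a Deligne-Mumford stack of finite type with a
quasi-smooth derived enhancement. The virtual tangent class is
\begin{equation}\label{Tvir}
T^{vir}_{\bM}=\OO^{\oplus2}-R\HH om_\pi(\bE,\bE)\,,
\end{equation}
where $\bE$ is the universal complex. The group $\CC^*$ acts by scaling $\sigma_1$, and
all these structures are $\TT\times\CC^*$-equivariant.

\subsection{Modifications}
Let $V$ be a discrete valuation ring containing $\CC$, with fraction field $K$ and
uniformizer $\varpi$. Fix a $K$-point $(E_K,\sigma_0,\sigma_1)$ of $\bM$.
An {\em extension} is a family $E$ of PT complexes over $V$ together with an identification
of its generic fiber with $E_K$. A {\em model} is an extension whose special fiber $E_0$
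lies in $\UU$. For an extension $E$, define integers by
$$\lambda_i(E)=\varpi^{\nu_i(E)}\,V\sigma_i\,,\qquad \nu(E)=r\,\nu_0(E)-2\,\nu_1(E)\,.$$

Rescaling the identification with $E_K$ by a power of $\varpi$ changes $(\nu_0,\nu_1)$ by a
multiple of $(2,r)$. As $r$ is odd, a model with $\nu(E)=0$ has exactly one rescaling with
$\nu_0=\nu_1=0$. The models with $\nu_0=\nu_1=0$ are the $V$-points of $\bM$ extending the
given $K$-point.

Let $E$ be an extension, and let $A\to E_0\to B$ be the triangle of a line $\ell$.
The {\em modification of $E$ along $\ell$} is the fiber $E'$ of the map $E\to\iota_*B$, where
$\iota$ is the inclusion of the special fiber. From the triangle
$B[1]\to\iota^*\iota_*B\to B$, we obtain a triangle
\begin{equation}\label{swap}
B\to E'_0\to A\,.
\end{equation}
So $E'$ is again an extension. At the generic point of the special fiber, $E$ is a free
module of rank $2$ over a discrete valuation ring, and $E'$ is the preimage of $\ell$.
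The modification raises $\nu_0$ by $1$ and $\nu_1$ by $c_1(B)\cdot f_1+1$. Hence
\begin{equation}\label{nu}
\nu(E')=\nu(E)+\xi(\ell)\cdot f_1\,.
\end{equation}

\begin{lemma}\label{lem:step}
The modifications of a model along $\ell_1$ and along $\ell_2$ are models.
The first raises $\nu$, and the second lowers $\nu$.
\end{lemma}

\begin{proof}
The line defined by $B$ in \eqref{swap} has class $-\xi(\ell_i)$. By Lemma \ref{lem:lines},
this class is positive on one of $f_1,f_2$ and negative on the other. So $E'_0\in\UU$.
The second claim follows from \eqref{nu}.
\end{proof}

\begin{lemma}\label{lem:path}
Let $E$ and $E'$ be models. Up to rescaling, $E'$ is obtained from $E$ by successive
modifications along lines $m_0,\ldots,m_{k-1}$, for some $k\geq0$, such that the odd integers
$\xi(m_i)\cdot f_1$ are weakly decreasing and all have the same sign.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:PT}(i), $\Hom(E,E')$ is a finite free $V$-module. An element vanishes on
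the special fiber exactly when it is divisible by $\varpi$. So the identity of $E_K$, multiplied
by a power of $\varpi$, extends to $\varphi:E\to E'$ with $\varphi_0\neq0$. At the generic point of
the special fiber, $\varphi$ has elementary divisors $(1,\varpi^k)$, again by Lemma \ref{lem:PT}(i).

If $k=0$, then $\varphi$ is an isomorphism by Lemma \ref{lem:PT}(ii). If $k>0$, let $m_0$ be the
generic kernel of $\varphi_0$, and let $E^1$ be the modification along $m_0$. The composition
$E^1\to E\to E'$ vanishes on the special fiber, so it equals $\varpi\varphi^1$. The morphism $\varphi^1$ has
elementary divisors $(1,\varpi^{k-1})$. If $k>1$, the generic kernel $m_1$ of $\varphi^1_0$ differs from
the line defined by $B$ in \eqref{swap}. By \eqref{antieff}, $\xi(m_0)-\xi(m_1)$ is then effective or zero.
After $k$ steps we reach $E'$, and the degrees of $\xi(m_i)$ on both $f_1$ and $f_2$ are weakly decreasing.

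Suppose $\xi(m_0)\cdot f_1>0>\xi(m_{k-1})\cdot f_1$. Then $m_0=\ell_1(E_0)$, so
$$\xi(m_{k-1})\cdot f_2\leq\xi(m_0)\cdot f_2<0\,.$$
By \eqref{swap}, $E'_0$ has a line of class $-\xi(m_{k-1})$, which is positive on both $f_1$ and $f_2$.
This contradicts $E'_0\in\UU$.
\end{proof}

\subsection{Properness}

\begin{proposition}\label{prop:proper}
The stack $\bM$ is proper.
\end{proposition}

\begin{proof}
We check the valuative criterion. If two models have $\nu_0=\nu_1=0$, then \eqref{nu} forces
$k=0$ in Lemma \ref{lem:path}. The identity of $E_K$ therefore extends to an isomorphism
between them. So $\bM$ is separated.

For existence, we may replace $K$ by a finite extension. Let $A_K\to E_K\to B_K$ be the triangle
of $\ell_1$. Since $P_\alpha$ is projective, $A_K$ and $B_K$ extend over $V$. The class of the triangle in
$\Ext^1(B_K,A_K)$ extends after multiplication by a power of $\varpi$, which does not change the
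isomorphism class of $E_K$. We obtain a model.

By Lemma \ref{lem:step}, we can first lower and then raise $\nu$ until we find a model $E$
whose modification $E'$ along $\ell_1$ satisfies
$$\nu(E)\leq0<\nu(E')=\nu(E)+w\,,\qquad w=\xi(\ell_1)\cdot f_1\,.$$
Now adjoin a $w^{th}$ root of $\varpi$, which multiplies $\nu$ by $w$. The proof of Lemma \ref{lem:path}
joins the pull-backs of $E$ and $E'$ by $w$ modifications, of which the first is along $\ell_1$.
The increments of $\nu$ begin with $w$, are weakly decreasing, and sum to $w^2$. So they all equal $w$.
Every step is therefore a modification along $\ell_1$, and every intermediate extension is a model.
The model reached after $-\nu(E)$ steps has $\nu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bilinear}}
Finiteness follows from Proposition \ref{prop:finite}, since $n'$ and $n''$ are bounded from
below when $P_\alpha\neq\emptyset$.

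The $\CC^*$-fixed locus of $\bM$ parameterizes the split complexes $A\oplus B$.
By \cite[Theorem 2.7]{PT} and $H^1(\OO_X)=0$, a family of PT complexes of rank $1$ is a family of
stable pairs, twisted by line bundles from $X$ and from the base. On the part of the fixed locus
which belongs to a wall $\alpha$, the trivialization $\sigma_0$ thus puts the universal complex in the form
$$\bE=\bA\otimes\mathcal N\ \oplus\ \bB\otimes\mathcal N^{-1}\,.$$
Let $w=\xi\cdot f_1$. Then $\sigma_1$ is a trivialization of
$\mathcal N^{w}\otimes\lambda_1(\bA\oplus\bB)$. So this part of the fixed locus is a root gerbe of degree $1/w$
over $P_\alpha$, and
$$z=c_1(\mathcal N)=\frac{t-\theta}{w}\,,\qquad \theta=c_1\big(\lambda_1(\bA\oplus\bB)\big)\in H^2_\TT(P_\alpha)\,,$$
where $t$ is the equivariant parameter of $\CC^*$.

Since $H^{>0}(\OO_X)=0$, the fixed part of the obstruction theory is the obstruction theory of
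$P_\alpha$. The moving part of \eqref{Tvir} is
$$-R\HH om_\pi(\bA,\bB)\,e^{-2z}-R\HH om_\pi(\bB,\bA)\,e^{2z}\,.$$
It has a global resolution because $P_\alpha$ is projective, and its inverse Euler class is
$\KK_\alpha(z)$. The virtual localization formula \cite{CKL,GP} gives
$$\int_{[\bM]^{vir}}D(\bE)=\sum_\alpha\frac1w\int_{[P_\alpha]^{vir}}
D\big(\bA e^z+\bB e^{-z}\big)\,\KK_\alpha(z)\,\Big|_{z=(t-\theta)/w}\,,$$
with the right side expanded in $t^{-1}$. The left side is a polynomial in $t$ by
Proposition \ref{prop:proper}. For any Laurent series $g$ in $z^{-1}$, the coefficient of $t^{-1}$ in
$g((t-\theta)/w)$ is $w\Res_zg$. Extracting the coefficient of $t^{-1}$ yields \eqref{bilinear}. \qed

\section{Theorem \ref{thm:rec}: reconstruction}\label{sec:rec}

\subsection{Overview}
The walls of $Y$ have
\begin{equation}\label{xiY}
\xi=aH_1-bH_2+mH_3\,,\qquad \xi^2=2\,(-bm,\,am,\,-ab)\,,
\end{equation}
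with $a$ and $b$ positive and odd.

Suppose a solution as in Theorem \ref{thm:rec} differs from the stable pairs theory.
Order the curve classes lexicographically by $(d_3,d_1+d_2)$, and let $(h,k)$ be the first value at
which the two systems differ. By hypothesis, $h>0$. For an integer $n$, set
$$\beta_j=(k-j,\,j,\,h)\,,\qquad n_j=n-j(h-1)\,,\qquad 0\leq j\leq k\,.$$
All the classes $\beta_j$ have virtual dimension
$$d=2(k+h)>k\,.$$
Let $x_j$ be the difference of the two systems in the class $(n_j,\beta_j)$. We choose $n$ so that
some $x_j$ is nonzero, and we will reach a contradiction.

\subsection{A family of linear equations}
Let $M_i=\OO_Y(H_2-H_1+iH_3)$. Let $\bA_j=\bI\otimes\OO_Y(jH_3)$, with $\bI$ of type $(n_j,\beta_j)$.
For an integer $s$, the class of $\bA_j+M_{s-j}$ on $Y$ has
$$c=H_2-H_1+sH_3\,,\qquad v_2=(s-k,\,-s,\,-h-1)\,,\qquad\chi=1-n\,.$$
It does not depend on $j$, and we denote it by $v_s$.

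We subtract the equations \eqref{bilinear} of the two systems for $v=v_s$.
By \eqref{degree} and \eqref{xiY}, the third degree of $\beta'+\beta''$ is $h-(ab-1)/2$. So the walls with
$ab>1$ cancel. A wall with $a=b=1$ has
$$L'=\OO_Y(jH_3)\,,\qquad L''=M_{s-j}\,,\qquad\beta'+\beta''=\beta_j$$
for some $0\leq j\leq k$. There are three cases.
\begin{itemize}
\item If $\beta'$ and $\beta''$ are both nonzero, both precede $\beta_j$, and the wall cancels.
\item If $\beta'=0$, we may assume $n'=0$. Then $n''+sh$ is independent of $s$, so the wall
contributes to neither system for $s\gg0$.
\item If $\beta''=0$, we may assume $n''=0$. Then $n'=n_j$.
\end{itemize}
For all sufficiently large $s$ and all $D$, we conclude that
\begin{equation}\label{lin1}
\sum_{j=0}^k\Res_z\,x_j\Big(D\big(\bA_je^z+M_{s-j}e^{-z}\big)\,\KK(z)\Big)=0\,,
\end{equation}
where $\KK$ is the kernel of the corresponding wall.

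We now remove the equivariant parameters. Let $e$ be the least degree of a monomial in the
generators of $\DD_{\mathrm{PT}}$ on which some $x_j$ is nonzero. On elements of degree $e$, the maps $x_j$
factor through the non-equivariant specialization. Restrict the $x_j$ to degree $e$, compose with a
suitable linear form on $R$, and extend by zero to the other degrees. Since \eqref{lin1} is homogeneous,
we obtain a nonzero solution of the non-equivariant equations. So we may assume that $\TT$ is
trivial and that the $x_j$ are supported in a single degree.

\subsection{Change of normalization}
For $i\geq1$, let $p_i(\gamma)$ be $i!$ times the degree $i$ part of $\sum_l\ch_l(\gamma)$.
The classes $p_i(\gamma)$ are linear in $\gamma$. As $\gamma$ runs through a basis, they freely generate the
algebra $\DD$ of descendents for any fixed Chern character. For a line bundle $L$ on $Y$,
\begin{equation}\label{shift}
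p_i(\gamma)\big(\bE+Le^u\big)=p_i(\gamma)(\bE)+u^i\int_Y\gamma\cdot\mathrm{ch}(L)\,.
\end{equation}

Let $\lambda(\bE)=c_1(R\pi_*(\bE\otimes\OO_C))$, where $C$ is a line of class $f_1$. It is a descendent of degree $1$.
Since $M_{s-j}$ has degree $-1$ on $C$, we have
$$\lambda\big(\bA_je^z+M_{s-j}e^{-z}\big)=z+\lambda(\bA_j)\,.$$
For every descendent $D$, the rule $\bE\mapsto D(\bE e^{-\lambda(\bE)})$ is again a descendent.
Its value on $\bA_je^z+M_{s-j}e^{-z}$ is $D(\bJ_j+M_{s-j}e^u)$, where
$$\bJ_j=\bA_j\,e^{-\lambda(\bA_j)}\,,\qquad u=-2z-\lambda(\bA_j)\,.$$
Define functionals on $\DD$ by
$$y_j(D)=x_j\big(D(\bJ_j)\big)\,.$$
They are supported in a single degree. They are not all zero, because
$\bI=\bJ_j\otimes(\det\bJ_j)^{-1}$.

To write the kernel in the new variables, let
$$\kappa(\omega)=\omega^\vee\,(1-e^{K_Y})\,\mathrm{td}(Y)\,,\qquad
\int_Y\kappa(\omega)\cdot\omega'=\chi(\omega,\omega')+\chi(\omega',\omega)\,.$$
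Let $\mu=\mathrm{ch}(M_0)$ and $\epsilon=\mu H_3$, so that $\mathrm{ch}(M_i)=\mu+i\epsilon$.
The Euler characteristics of $\OO_Y(\pm\xi)$ vanish when $a=b=1$, so $\Theta$ has rank $-d$.
By Serre duality and Grothendieck-Riemann-Roch,
\begin{equation}\label{kernelu}
\KK=\pm\,u^{-d}\exp\Big(-\sum_{i\geq1}\frac{p_i(\kappa(\mu))+(s-j)\,p_i(\kappa(\epsilon))}{i\,u^i}\Big)\,,
\end{equation}
with the descendents evaluated on $\bJ_j$. The sign is $(-1)^{\chi(M_{s-j},A_j)}$, which is $(-1)^{sh}$ times
a sign independent of $s$. We absorb the latter into $y_j$. The residue in $z$ is $-\frac12$ times the
residue in $u$.

The class $\epsilon$ is that of a line bundle on a fiber $S=\PP^1\times\PP^1$ of the third projection.
From $H_3^2=0$ and $\chi(\OO_S)=\chi(K_S)$, we find
\begin{equation}\label{orth}
\int_Y\kappa(\epsilon)\,\epsilon=\int_Y\kappa(\epsilon)\,\mu=\int_Y\kappa(\mu)\,\epsilon=0\,.
\end{equation}
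By \eqref{shift}, the descendents $p_i(\kappa(\epsilon))$ do not see the summand $M_{s-j}e^u$.
For any monomial $Q$ in these descendents, the functionals $y_j(Q\,\cdot)$ therefore satisfy the same
equations as the $y_j$. Choose $Q$ of maximal degree such that these functionals are not all zero,
and replace $y_j$ by $y_j(Q\,\cdot)$. Now every $y_j$ annihilates the ideal generated by the
$p_i(\kappa(\epsilon))$, and the dependence on $s$ and $j$ drops out of \eqref{kernelu}.

Equation \eqref{lin1} has become
\begin{equation}\label{lin2}
\sum_{j=0}^k\Res_u\,u^{-d}\,y_j\big(D_{s-j}(u)\,\Psi(u)\big)=0\,,\qquad
\Psi(u)=\exp\Big(-\sum_{i\geq1}\frac{p_i(\kappa(\mu))}{i\,u^i}\Big)\,,
\end{equation}
where $D_{s-j}(u)$ is obtained from $D$ by the substitution \eqref{shift} with $L=M_{s-j}$.
For each $D$, the left side is a polynomial in $s$. Hence \eqref{lin2} holds identically in $s$.

\subsection{Proof of Theorem \ref{thm:rec}}
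Let $\DD^0\subset\DD$ be generated by the $p_i(\gamma)$ with $\int_Y\gamma\epsilon=0$. Since
$$\int_Yf_3\,\epsilon=1\,,\qquad\int_Yf_3\,\mu=0\,,$$
the algebra $\DD$ is the polynomial ring over $\DD^0$ in the $p_i(f_3)$.
The coefficients of $\Psi$ lie in $\DD^0$ by \eqref{orth}. Introduce variables $t_1,t_2,\ldots$, and set
$$\tau=\sum_{i\geq1}t_i\,p_i(f_3)\,,\qquad\phi(u)=\sum_{i\geq1}t_iu^i\,.$$
For $P\in\DD^0[u]$, define
$$G_P(u)=u^{-d}\sum_{j=0}^ke^{-j\phi(u)}\,y_j\big(P\,e^\tau\,\Psi(u)\big)\ \in\ \QQ[t_1,t_2,\ldots]((u))\,.$$

\vspace{5pt}
\noindent{\bf Step 1.} The series $G_P$ has no pole at $u=0$, for every $P$.
\vspace{5pt}

On $\DD^0$, the substitution \eqref{shift} with $L=M_{s-j}$ is independent of $s$ and $j$.
It defines a $\QQ[u]$-linear automorphism of $\DD^0[u]$. As $G_P$ is $\QQ[u]$-linear in $P$, we may assume
that $P$ is the image of an element $D^0\in\DD^0$. Equation \eqref{lin2} for $D=D^0e^\tau$ then reads
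$$\Res_u\,e^{s\phi(u)}\,G_P(u)=0\,.$$
Comparing powers of $s$, we obtain $\Res_u\phi^mG_P=0$ for all $m\geq0$. If $G_P$ had a pole of order
exactly $m+1$, this residue would be $t_1^m$ times the leading coefficient. So there is no pole.

\vspace{5pt}
\noindent{\bf Step 2.} The functionals $y_j$ vanish.
\vspace{5pt}

Otherwise, choose a homogeneous $P\in\DD^0$ of maximal degree for which the polynomials
$$g_j=y_j(Pe^\tau)\in\QQ[t_1,t_2,\ldots]$$
are not all zero. The coefficients of $\Psi-1$ are elements of $\DD^0$ of positive degree, so they do not
contribute to $G_P$. By Step 1,
$$\sum_{j=0}^kg_j\,e^{-j\phi(u)}=O(u^d)\,.$$
Since $e^{-\phi(u)}=1-t_1u+\cdots$, the polynomial $\sum_jg_jZ^j$ vanishes to order $d$ at $Z=1$.
Its degree is at most $k<d$, so all the $g_j$ are zero, contrary to the choice of $P$.

\vspace{5pt}
Step 2 contradicts the construction of the $y_j$. The two systems are therefore equal. \qed

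\section{Theorem \ref{thm:vertex}: the $3$-leg vertex}\label{sec:vertex}

Let $\TT=(\CC^*)^3$. By the localization formula of \cite{PTv}, the descendent invariants of a
nonsingular toric $3$-fold are sums, over assignments of partitions to the invariant curves, of
products of descendent vertices and explicit edge factors. In a vertical class of $Y$, the partitions
in the third direction are empty. By Theorem \ref{thm:rec}, the $2$-leg vertex and the bilinear
equations determine the full equivariant theory of $Y$. It remains to extract the $3$-leg vertex
from that theory.

Fix partitions $\mu^1,\mu^2,\mu^3$. Let $\Gamma\subset Y$ be the invariant Cohen-Macaulay curve with these
cross-sections along the three invariant lines through $o$. Let $\beta=[\Gamma]$, and fix $n$.
Let $x\neq o$ be a fixed point of $Y$. On a connected component of $P_n(Y,\beta)^\TT$, the class
$\ch_i([x])$ is a scalar plus a nilpotent. The scalars are the components of the Chern character of
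the virtual representation $\bI|_x$. They determine the character of $F$ on the affine chart at $x$,
and hence the three partitions and the length of the cokernel at $x$.

There are finitely many components. By the Chinese remainder theorem, there is a polynomial $\Pi$
in the classes $\ch_i([x])$ with $x\neq o$, over the fraction field of $R$, with the following property.
It restricts to $1$ on the components where the pair agrees with $\OO_Y\to\OO_\Gamma$ away from $o$, and
it restricts to $0$ on all the others. For a polynomial $D$ in the classes $\ch_i([o])$, the invariant
$$\langle\Pi\cdot D\rangle_{n,\beta}$$
is then one coefficient of the vertex with legs $\mu^1,\mu^2,\mu^3$ and insertion $D$, multiplied by three edge
factors and three leading coefficients of $1$-leg vertices. These six factors are explicit nonzero ratios
of weights. As $n$ varies, we obtain every coefficient of the vertex. \qed

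\section{Examples}\label{sec:examples}

\subsection{A closed subsystem}
We work non-equivariantly on $Y$. Let $c=H_1+H_2$ and $v_2=-kf_3$. By \eqref{degree} and \eqref{xiY},
the class $\beta'+\beta''$ can be effective only for $m=0$, and then
$$\beta'+\beta''=\Big(k-\frac{ab-1}2\Big)f_3\,.$$
So these equations involve only the multiples of $f_3$.

Let $k=1$ and $v_3=(1-n)\pt$, where $\pt$ is the class of a point. Two walls have $\xi=H_1-H_2$ and a
pair of type $(n,f_3)$ on one side. Their kernels begin with $(-1)^n(2z)^{-2}$. If $n=1$, there are two
more walls, with
$$\xi=3H_1-H_2\qquad\text{and}\qquad\xi=H_1-3H_2\,.$$
For these, $P_\alpha$ is a point and $\KK_\alpha=(2z)^{-4}$.

\subsection{Solving for a series}
Let $D=\ch_2(f_1)\cdot\ch_2(f_1+f_2)^2$. On the last two walls, $D$ takes the values $12z^3$ and $4z^3$.
On the first two, $\ch_2(f_1+f_2)^2$ does not involve $z$ and already has degree $d_{f_3}=2$.
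Equation \eqref{bilinear} is
$$2\cdot\frac{(-1)^n}{4}\,\big\langle\ch_2(f_1+f_2)^2\big\rangle_{n,f_3}+\delta_{n,1}\Big(\frac{12}{16}+\frac4{16}\Big)=0\,.$$
With no information about the moduli spaces, we find
$$\sum_nq^n\,\big\langle\ch_2(f_1+f_2)^2\big\rangle_{n,f_3}=2q\,.$$

\subsection{A direct check}
Let $n=1$ and $D=\ch_2(f_1)\,\ch_2(\pt)$. The space $P_1(Y,f_3)$ is $\PP^1\times\PP^1$, with divisor classes
$h_1$ and $h_2$. On the first two walls,
$$D=(z-h_2)(z^2-h_1h_2)\,,$$
and the kernels are
$$\frac{-1}{(2z+h_1-h_2)(2z-h_1-3h_2)}\,,\qquad\frac{-1}{(2z+h_1-h_2)(2z+3h_1+h_2)}\,.$$
On the last two walls, $D$ takes the values $3z^3$ and $z^3$. The four residues cancel:
$$\frac18-\frac38+\frac3{16}+\frac1{16}=0\,.$$

\end{document}
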